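\documentclass{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\vs}{\varsigma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{open}{Open Problem}
\numberwithin{equation}{section}

\begin{document}
\title{De Giorgi's conjecture for quasilinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider entire solutions of
$$\div\big(\Phi'(|\nabla u|^2)\nabla u\big)=W'(u)\quad\text{in }\R^n,$$
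where $W$ is an even double-well potential. The operators include the prescribed mean curvature operator and the $p$-Laplacian with $p\ge2$. We prove that stable solutions are one-dimensional when $n\le7$ and that monotone solutions are one-dimensional when $n\le 8$. Nothing is assumed on the growth of the energy or on the limits at infinity. For quasilinear operators these statements were known for $n=2$ and $n\le3$, respectively. The proof combines a linear equation for the defect in the gradient bound of Caffarelli, Garofalo and Segala, two differential inequalities on the zero set, and the stable Bernstein theorem.
\end{abstract}
\maketitle

\noindent{\it\footnotesize 2020 Mathematics Subject Classification.} {\footnotesize 35J62, 35J92, 35J93, 35B08, 35B35.}\\
{\it\footnotesize Keywords: quasilinear elliptic equations, De Giorgi's conjecture, stable solutions, Hamiltonian identity, prescribed mean curvature.}

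\tableofcontents

\section{Introduction}

The qualitative theory of bounded entire solutions of
\begin{equation}\label{main}
\div\big(\Phi'(|\nabla u|^2)\nabla u\big)=W'(u)\quad\text{in }\R^n
\end{equation}
goes back to Caffarelli, Garofalo and Segala \cite{cgs}. Besides the Allen--Cahn equation $\Delta u=u^3-u$, the principal examples are
\begin{align}
\div\Big(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\Big)&=u^3-u,\label{ex1}\\
\div\big((\epsilon+|\nabla u|^2)^{\frac{q-2}2}\nabla u\big)&=u^3-u,\qquad \epsilon>0,\ q>1,\label{ex2}\\
\div\big(|\nabla u|^{p-2}\nabla u\big)&=-u(1-u^2)^{p-1},\qquad p\ge2.\label{ex3}
\end{align}
Put $\alpha(s)=s\Phi'(s^2)$ and $\Psi(s)=s\alpha(s)-\frac12\Phi(s^2)$. We work under the following conditions, for some $p\ge2$. All three examples satisfy them, the first two with $p=2$.
\begin{itemize}
\item[] Condition ($\Phi$). $\Phi(s)=s^{p/2}\Phi_0(s)$ with $\Phi_0\in C^\infty([0,\infty))$ and $\Phi_0(0)>0$, and $\alpha'(s)>0$ for $s>0$.
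\item[] Condition (W). $W(u)=(1-u^2)^pW_0(u)$ with $W_0$ smooth, even and positive on $[-1,1]$. Moreover $W'<0$ on $(0,1)$, $W''(0)<0$ and $W(0)<\sup\Psi$.
\end{itemize}
A \emph{solution} is a weak solution $u\in C^1(\R^n,[-1,1])$ with bounded gradient. The gradient bound is automatic for \eqref{ex2} and \eqref{ex3}. Let $Q=\Psi^{-1}\circ W$, and define the profile $g$ by $g'=Q(g)$, $g(0)=0$. The solutions $g(a\cdot x+b)$ with $|a|=1$ are called \emph{planar}. They give equality in the following extension of Modica's estimate.

\begin{thmA}[\cite{cgs}]
Every solution satisfies $|\nabla u|\le Q(u)$.
\end{thmA}

\begin{dfn}
Let $\cA=\Phi'(|\nabla u|^2)I+2\Phi''(|\nabla u|^2)\nabla u\otimes\nabla u$. A solution is \emph{stable} if
$$\mathcal Q(\xi):=\int_{\R^n}\cA\nabla\xi\cdot\nabla\xi+W''(u)\xi^2\ge0$$
for all Lipschitz $\xi$ with compact support. It is \emph{monotone} if $\partial_nu>0$.
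\end{dfn}

De Giorgi conjectured in 1978 that monotone solutions of the Allen--Cahn equation are planar when $n\le8$. This was proved by Ghoussoub and Gui \cite{gg} for $n=2$, by Ambrosio and Cabr\'e \cite{ac} for $n=3$, and by Savin \cite{sav} for $n\le8$ when $u\to\pm1$ as $x_n\to\pm\infty$. In 2026, Chan, Fern\'andez-Real, Figalli, Florit-Simon and Serra \cite{cfffs} and Liu, Luo, Wang, Wei, Wei and Wu \cite{l1} classified the stable solutions in $\R^3$; see also \cite{l2}. The preprint \cite{oai} of OpenAI treats stable solutions in $\R^7$ and monotone solutions in $\R^8$ of $\Delta u=u^3-u$. Nonplanar examples exist one dimension higher, by Pacard and Wei \cite{pw} and del Pino, Kowalczyk and Wei \cite{dkw}.

Much less is known for quasilinear operators. Danielli and Garofalo \cite{dg} and Farina, Sciunzi and Valdinoci \cite{fsv} obtained one-dimensional symmetry of stable solutions for $n=2$ and of monotone solutions for $n\le3$. Fazly \cite{faz} studied symmetric systems in the same dimensions. Valdinoci, Sciunzi and Savin \cite{vss} extended Savin's theorem, with its assumption on the limits, to the $p$-Laplacian.

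In this paper we reach the conjectured dimensions for \eqref{main}. Theorems \ref{thm7} and \ref{thm8} state that, under ($\Phi$) and (W),
\begin{itemize}
\item every nonconstant stable solution is planar when $n\le7$;
\item every monotone solution is planar when $n\le8$.
\end{itemize}
By \cite{pw,dkw}, neither dimension can be raised for this class. We do not use the classification theorems of \cite{cfffs,l1,l2,oai}. We do rely on the following recent theorem of Hong, Li and Wang.

\begin{thmB}[{\cite[Theorem 1.1]{hlw}}]
The image of a complete, connected, two-sided, stable minimal immersion of a six-manifold without boundary into $\R^7$ is a hyperplane.
\end{thmB}

Here is the idea. Let $d(x)$ be the scale below which the zero set near $x$ is a single, almost flat sheet. Let $N$ be a weighted count of the unit balls in which $d$ is bounded. Each such ball carries a definite amount of curvature. We compare $N$ with the total curvature and interaction of the sheets in $\{d\le s\}$. A differential inequality for the gap between sheets, together with Theorem B, shows that this total grows at most like $s^{4+\epsilon}N$ for every $\epsilon>0$. A differential inequality for the reach shows that it is either $O(N)$ or grows faster. So it is $O(N)$, and a cut-off at a well chosen scale contradicts stability. No bound on the number of sheets is needed.

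Several ideas come from earlier work. Combining stability with a penalized reach is an idea of \cite{oai}. The two-point computation for the reach is that of Andrews \cite{and} and Brendle \cite{bre}, and we integrate it in the manner of Schoen, Simon and Yau \cite{ssy}. The description of stable layers by a Toda system is due to Wang and Wei \cite{ww}, and our exponential weights are those of Farina \cite{far}. We obtain the Toda force from the maximum principle for the defect in Theorem A. This replaces a Lyapunov--Schmidt reduction, and it tolerates the degeneracy of the operator between two sheets.

Section \ref{s2} contains Hamiltonian identities and comparison estimates. In Section \ref{s3} we prove geometric Poincar\'e inequalities and a flatness theorem. Section \ref{s4} transfers stability to the zero set. The gap and the reach are studied in Section \ref{s5}, and the De Giorgi type results are proved in Section \ref{s6}.

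\section{Hamiltonian identities and comparison estimates}\label{s2}

From now on $u$ is a nonconstant stable solution, $n\ge3$, $k=n-1$ and $Z=\{u=0\}$. Unless stated otherwise, constants depend only on $n$, $\Phi$ and $W$. By Theorem A we may alter $\Phi$ for large arguments so that $\alpha'(s)\asymp s^{p-2}$ for all $s$. The function $Q/(1-u^2)$ is smooth and positive on $[-1,1]$. Hence $|u|<1$, and
$$u=g(z),\qquad \vs:=|\nabla z|\le1 .$$
Set
$$\lambda=-Q'(1),\qquad \omega=p\lambda,\qquad \rho(t)=g'(t)\,\alpha(g'(t)),\qquad \sigma=\int_\R\rho .$$
Then $\rho$ is even, $\rho(t)\asymp W(g(t))\asymp e^{-\omega|t|}$, and $(\log\rho)'\to\mp\omega$ as $t\to\pm\infty$.

Write $w=|\nabla u|$. Where $w>0$, put $\nu=\nabla u/w$ and $H=\div\nu$, and let $A$ be the second fundamental form of the level sets. There \eqref{main} reads
\begin{equation}\label{zeq}
\alpha'(w)z_{\nu\nu}+\frac{\alpha(w)}w(\Delta z-z_{\nu\nu})=Q'(u)\big(\alpha'(Q)-\vs^2\alpha'(w)\big).
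\end{equation}
After division by $Q^{p-2}$, this is an equation of $p$-Laplace type whose structure is uniform in $u\in[-1,1]$. By \cite{tol}, $\nabla z$ is uniformly H\"older continuous. Since $p\ge2$, stable solutions form a compact set in $C^1_{loc}$. Also $w^{p/2}\in H^1_{loc}$, so the set $\{w=0\}$ can be cut off by a function of $w$ in the integrations by parts below. Every affine function $L$ with $|\nabla L|=1$ solves \eqref{zeq}. Interpolation and linear estimates give, for small $\delta$,
\begin{equation}\label{aff}
|z-L|\le\delta\ \text{ in }B_1\quad\Longrightarrow\quad \|z-L\|_{C^j(B_{1/2})}\le C_j\delta\ \text{ for all } j .
\end{equation}

Define
$$J=w\alpha(w),\qquad \cP=W(u)-\Psi(w)\ge0,\qquad \be=\tfrac12\Phi(w^2)+W(u)=J+\cP .$$
Note that $\cP\asymp\rho(z)(1-\vs)$.

\begin{lemma}\label{ident}
The tensor $\mathbf T=J(I-\nu\otimes\nu)+\cP I$ is divergence free, and $R^{-k}\int_{B_R}\be$ is nondecreasing in $R$. Where $w>0$ we have $\partial_\nu\cP=JH$, $|\nabla\cP|\le CJ|\nabla\nu|$, and
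\begin{equation}\label{Peq}
\cL\cP:=\div\Big(\frac{\partial_\nu\cP}{J}\,\nu+\frac{\nabla_T\cP}{w^2\alpha'(w)}\Big)=H^2-|A|^2,
\end{equation}
where $\nabla_T$ is the gradient along the level sets.
\end{lemma}

\begin{proof}
$\mathbf T$ is the stress-energy tensor, and $\operatorname{tr}\mathbf T\ge k\be$ gives the monotonicity, as in \cite{cgs}. The equation $\alpha'w_\nu+\alpha H=W'$ gives $\partial_\nu\cP=JH$. Also $\nabla_T\cP=-w\alpha'\nabla_Tw=-w^2\alpha'\partial_\nu\nu$. So the vector field in \eqref{Peq} is $H\nu-\partial_\nu\nu$, whose divergence is $H^2-|A|^2$.
\end{proof}

Fix $t_0$ so large that $Q'(u)\le-\lambda/2$ and $W''(u)\asymp(1-u)^{p-2}$ for $z\ge t_0$.

\begin{lemma}\label{ball}
Suppose that $R$ is large and $B_R(X_0)\cap Z=\emptyset$. Then in this ball, with $t=R-|X-X_0|$,
$$|z|\ge t-C\log\frac{R+1}{R-t+1}.$$
In particular $W(u)\le C(1+D)^Ce^{-\omega D}$ in $\R^n$, where $D=\dist(\cdot,Z)$.
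\end{lemma}

\begin{proof}
A nonnegative stable solution equals $1$. Otherwise a limit of translates attains a minimum below $1$. By the strong maximum principle this limit is constant, hence $0$, which is unstable. By compactness, $|z|\to\infty$ as $D\to\infty$.

Let $X_0=0$ and $u>0$ in $B_R$. Let $z_R$ be the radial $C^2$ function that vanishes on $\partial B_R$ and has inward slope
$$\vs=\frac{|X|}{|X|+b(t)},\qquad b(t)=K\big(1+e^{K(2t_0-t)}\big).$$
Insert it in \eqref{zeq} and multiply by $(|X|+b)/\alpha'(Q)$. The left side minus the right side is at least $cb-C$ where $z_R\ge t_0$, and at least $c\vs^{p-1}|b'|-Cb$ everywhere. So $z_R$ is a strict subsolution if $K$ is large and $R\ge R_0(K)$. For large $R$ we have $z>z_{R_0}$ in $B_{R_0}$. Increasing the radius from $R_0$ to $R$ produces no interior contact. Hence $z\ge z_R$.
\end{proof}

The next lemma needs no information on $Z$ outside the ball.

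\begin{lemma}\label{contact}
In Lemma \ref{ball}, let $y\in Z\cap\partial B_R(X_0)$ and let $\bn$ be the inner normal at $y$. Then $Z\cap B_1(y)$ is a smooth graph and, as $R\to\infty$,
$$|A(y)|\le C/R,\qquad H^{\bn}(y):=(\bn\cdot\nu)H(y)\le o(1/R).$$
\end{lemma}

\begin{proof}
Let $y=0$, $\bn=e_n$, $X=(x',t)$, and $u>0$ in the ball. Lemma \ref{ball} and $|\nabla z|\le1$ give $|\nabla z(0)|\ge1-C/R$ and, on compact sets,
\begin{equation}\label{lowphi}
\varphi:=R(z-t)\ge-\tfrac12|x'|^2-Ct_+-o(1).
\end{equation}
Since $\varphi(0)=0$, Harnack's inequality along chains of balls and \eqref{aff} bound $\varphi$ in $C^\infty_{loc}$. This proves the first two claims.

Let $\varphi$ now denote a limit. It solves $\rho\Delta'\varphi+(\hat\rho\varphi_t)_t=0$ in $\R^n$, where $\hat\rho=g'^2\alpha'(g')\asymp\rho$. We must show $\Delta'\varphi(0)\le0$. The function $\bar P=-\hat\rho\varphi_t$ is nonnegative and solves $(\bar P_t/\rho)_t+\Delta'\bar P/\hat\rho=0$. By Harnack's inequality, an extremal nonnegative solution of this equation dominates a multiple of each of its $x'$-translates. So it has the form $e^{\xi\cdot x'}b(t)$. By Choquet's theorem $\bar P$ is an integral of such functions.

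By \eqref{lowphi}, $\psi=\varphi+\frac12|x'|^2+C\sqrt{1+t^2}$ is nonnegative, and $\rho\Delta'\psi+(\hat\rho\psi_t)_t\le C\rho$. Test this in $t$ with $\chi=(1-\epsilon|\int_0^t\hat\rho^{-1}|)_+$, and put $\bar\psi=\int\rho\chi\psi\,dt$. Using $\varphi_t\le0$ in the second step, we get
$$\Delta'\bar\psi\le C+2\epsilon\psi(\cdot,0)\le C+C\epsilon\bar\psi .$$
As $\epsilon$ is arbitrary, the spherical means of $\psi(\cdot,0)$ grow subexponentially. So do those of $\int_0^1\bar P\,dt\le C\psi(\cdot,0)+C$. Hence only $\xi=0$ occurs, and $\bar P=\bar P(t)$. Then $\Delta'\varphi=\bar P'/\rho$ is a constant, and \eqref{lowphi} forces $\bar P(+\infty)=0$. Since $\bar P\ge0$, the constant is nonpositive.
\end{proof}

\begin{lemma}\label{slab}
Suppose that $u>0$ in $\{|x'|<b^{4/3},\ 0<x_n<b\}$, with $b\to\infty$. The following hold for $|x'|\le b$.
\begin{enumerate}
\item[(i)] $z\ge x_n-C/b-Ce^{-\omega(b/2-x_n)}$ for $0\le x_n\le b/2$.
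\item[(ii)] If both horizontal faces lie within distance $o(1)$ of $Z$, then for bounded $\tau=x_n-b/2$,
$$\cP=(c_0+o(1))e^{-\omega b/2},\qquad \nabla z\to\vs_0(\tau)e_n,\qquad \frac{Q^2\alpha'(w)}{\cP}\to\frac{\omega}{|\vs_0'(\tau)|}.$$
Here $c_0>0$ is a constant, and $\vs_0$ is a fixed odd function decreasing from $1$ to $-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $P>0$, let $z_P$ be the one-dimensional solution with $\cP\equiv P$ that is positive between consecutive zeros $0$ and $b_P$. Then $1-z_P'\asymp Pe^{\omega z_P}$ on $[0,b_P/2]$. Integration gives $0\le t-z_P(t)\le CPe^{\omega t}$ and $P=(c_0+o(1))e^{-\omega b_P/2}$. Near $b_P/2$ the slope converges to the solution of $|\vs_0|^{p-2}\vs_0'=-\lambda(1-|\vs_0|^p)$, $\vs_0(0)=0$. Moreover $Q^2\alpha'(w)/P$ tends to $p|\vs_0|^{p-2}/(1-|\vs_0|^p)=\omega/|\vs_0'|$.

We compare $z$ with translates of $z_P$ in $\{t_0+1<x_n<b-t_0-1\}$. On the horizontal faces of this slab, Lemma \ref{ball} gives $z\ge t_0+1-C/b$. In case (ii) also $z\le t_0+1+o(1)$ there. Let $v_i=1-u_i$ correspond to two solutions with $z_i\ge t_0$, and suppose $h=(v_1-v_2)_+$ vanishes on these faces. Test the difference of the equations with $h\chi(x')^2$. Since $|\nabla v_i|\le Cv_i$ and $W''\asymp v^{p-2}$,
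$$\int(v_1+v_2)^{p-2}h^2\chi^2\le C\int(v_1+v_2)^{p-2}h^2|\nabla\chi|^2 .$$
Take $\chi=e^{-c|x'|}$, cut off at the lateral boundary. We get $h\le e^{-cb^{4/3}}$ for $|x'|\le2b$, which is negligible since $v_i\ge e^{-Cb}$. This gives (i). In case (ii) it gives $z=z_P+o(1)$ with $b_P=b$, and the convergence holds in $C^1$.
\end{proof}

\section{Geometric Poincar\'e inequalities and flatness}\label{s3}

Let $\mu=w^2\sum_j\cA\nabla\nu_j\cdot\nabla\nu_j$ where $w>0$, and $\mu=0$ elsewhere. Then $\mu\asymp J|\nabla\nu|^2$ and $\mu\ge J|A|^2$. The first inequality below is that of Sternberg and Zumbrun \cite{sz}; see \cite{fsv,faz} for quasilinear operators.

\begin{lemma}
For Lipschitz $\eta$ with compact support, unit vectors $e$, and large $T$,
\begin{align}
\int\mu\eta^2&\le\int w^2\cA\nabla\eta\cdot\nabla\eta,\label{SZ}\\
\int\mu\eta^2&\le C\int J|\nu-e|^2|\nabla\eta|^2,\label{rev}\\
\int_{\{|z|\ge T\}}\be\,\eta^2&\le\frac CT\int J\eta^2+C\int J|\nabla\eta|^2.\label{tail}
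\end{align}
\end{lemma}

\begin{proof}
Differentiating \eqref{main} gives $w(\div(\cA\nabla w)-W''w)=\mu$ and $\div(w^2\cA\nabla\nu)=-\mu\nu$. Testing stability with $(w-\epsilon)_+\eta$ and letting $\epsilon\to0$ yields \eqref{SZ}. Let $\psi=1-\nu\cdot e$. The equation for $\nu$, and \eqref{SZ} applied to $\psi\eta$, give
$$\int\mu(1-\psi)\eta^2=-\int w^2\cA\nabla\psi\cdot\nabla\eta^2,\qquad \int\mu\psi\eta^2\le\int\psi^2w^2\cA\nabla\eta\cdot\nabla\eta .$$
Add these and use $|\nabla\psi|\le|\nu-e||\nabla\nu|$ to get \eqref{rev}. For \eqref{tail}, test \eqref{main} with $\operatorname{sign}(u)(1-|u|)\chi(|z|)\eta^2$, where $\chi$ rises linearly from $0$ to $1$ on $[T/2,T]$, and use Young's inequality.
\end{proof}

\begin{lemma}\label{zero}
If $\mu\equiv0$, then $u$ is planar. Consequently, if $u_j$ are stable, $u_j(0)=0$, and $\mu_j\to0$ in $L^1_{loc}$, then a subsequence of $z_j$ converges smoothly to a linear function of slope one.
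\end{lemma}

\begin{proof}
The normal $\nu$ is locally constant in $\{w>0\}$, and $w$ is locally constant on level sets. So the components of $\{w>0\}$ are parallel slabs, $u$ is one-dimensional, and $\cP$ is constant. Suppose $\cP>0$. Then $u$ has consecutive critical points $a<b$, at which $W'(u)\ne0$. In one dimension $\xi=|u'|1_{(a,b)}$ satisfies $\mathcal Q(\xi)=0$. Its flux $\alpha'(w)\xi'$ does not vanish at $a$ and $b$, so $\xi$ is not a critical point of $\mathcal Q$. This contradicts stability. Hence $\cP=0$. The last claim follows by compactness and \eqref{aff}.
\end{proof}

Let $\Theta(u)=\int_0^u\alpha(Q)$, so that $\Theta(1)-\Theta(-1)=\sigma$. By convexity of $\Phi(s^2)$,
\begin{equation}\label{cal}
\be\ge|\nabla\Theta(u)|,\qquad \be-\partial_e\Theta(u)\ge\tfrac12J|\nu-e|^2 .
\end{equation}
The next result is a counterpart, for stable solutions of \eqref{main}, of the flatness theorems of Savin \cite{sav} and Wang \cite{wang}. It holds in every dimension.

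\begin{prop}\label{flat}
Let $u_j$ be stable solutions and $R_j\to\infty$. Suppose that
$$\int_{B_{R_j}}\be_j-\partial_n\Theta(u_j)=o(R_j^k).$$
Let $x_j\in Z_j\cap B_{R_j/2}$. Then the following hold along subsequences.
\begin{enumerate}
\item[(i)] $z_j(x_j+\cdot)$ converges smoothly to a linear function of slope one.
\item[(ii)] Let $\varrho_j\to\infty$ and $\varrho_j=o(R_j)$, and rescale about $x_j$ by $\varrho_j$. Then $Z_j$ converges locally to a hyperplane, and the energy converges to $\sigma\mathcal H^k$ on that hyperplane.
\end{enumerate}
\end{prop}

\begin{proof}
We drop the index $j$. By the hypothesis and Lemma \ref{ident}, $\int_{B_\varrho(x)}\be\le C\varrho^k$ for $\varrho\le R/2$. Let
$$\cE(\varrho)=\min_{|e|=1}\varrho^{-k}\int_{B_\varrho(x)}J|\nu-e|^2 .$$
By \eqref{cal}, $\cE(R/2)\to0$.

\emph{Step 1.} Consider any sequence with this energy bound for which $\varrho\to\infty$ and $\cE(\varrho)\to0$, with optimal direction $e_n$. By \eqref{tail}, the set $\{|z|\ge T\}$ locally carries energy at most $C\varrho^k/T$. By \eqref{SZ} and Lemma \ref{zero}, $u$ is close to a planar solution on all but $O(\varrho^{k-2})$ of the unit cubes that meet $\{|z|\le T\}$. Hence $\be-\partial_n\Theta(u)\to0$ in $L^1_{loc}(B_1)$ after rescaling. The $BV$ limit of $\Theta(u)$ takes only the values $\Theta(\pm1)$, and it is a nondecreasing function of $x_n$. So the energy converges to $\sigma\mathcal H^k$ on a horizontal plane. By monotonicity, every limit point of $Z$ lies on this plane. The plane therefore passes through the origin, and by Lemma \ref{ball} the energy away from it is $O(e^{-c\varrho})$.

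\emph{Step 2.} We claim that there is $\theta\in(0,\frac14)$ such that
\begin{equation}\label{decay}
\cE(\theta\varrho)\le\tfrac12\big(\cE(\varrho)+e^{-\sqrt\varrho}\big)
\end{equation}
when $\cE(\varrho)$ is small and $\varrho$ is large. Take a sequence as in Step 1 and put $\cE=\cE(\varrho)+e^{-\sqrt\varrho}$. Rescale, and work in $\{|x'|,|x_n|<\frac12\}$. Boundary terms on the top and bottom are $o(\cE)$. By \eqref{rev}, $\int J|\nabla\nu|^2\le C\cE$.

For a function $\psi$ on the sphere let $f^\psi(x')=\int J\nu_n\psi(\nu)\,dx_n$. The curl of $J\nu$ is $\alpha'\nabla_Tw\wedge\nabla u$. It is $O(J|\nabla\nu|)$, and its horizontal components are $O(J|\nu'||\nabla\nu|)$. Hence
\begin{equation}\label{BV}
|\nabla f^\psi|\le C\int J(|\psi|+|D\psi|)|\nabla\nu|\,dx_n .
\end{equation}
So $f^{\nu'}/\sqrt\cE$ converges in $L^1$, along a subsequence, to a field $\sigma V(x')$. It is divergence free because $\div\mathbf T=0$. It is curl free because $f^{\nu'}-\int J\nu'dx_n$ and the curl of $\int J\nu'dx_n$ are $O(\cE)$ in $L^1$. Thus $V$ is harmonic.

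Let $h(x')=\cE^{-1}\int J|\nu-e_n-\sqrt\cE\,V|^2dx_n$ and fix $T$. Outside a set of $x'$ of measure $o(1)$, the integral of $\be-\partial_n\Theta(u)$ over the vertical line is $o(1)$, and that of $J|\nabla\nu|^2$ is at most $\varrho\cE$. On such a line $u$ is close to a translate of the rescaled profile. So $\{|z|\le T\}$ is a single interval of length $O(1/\varrho)$, on which $\nu$ oscillates by $o(\sqrt\cE)$. By \eqref{tail}, the integrals of $J$ and of $\cE^{-1}J|\nu-e_n|^2$ over $\{|z|\ge T\}$ are at most $C/T$. Therefore $h\to0$ in measure.

We show that $h$ is locally equi-integrable. Write $|\nu-e_n|^2=\nu_n\psi_1+\psi_2$, with $\psi_1$ supported in $\{|\nu_n|\ge\frac14\}$ and $\psi_2\ge0$ supported in $\{|\nu_n|\le\frac12\}$. By \eqref{BV}, $f^{\psi_1}/\cE$ is bounded in $BV$. Next, test $\div(J(I-\nu\otimes\nu))=-\nabla\cP$ with $x_n\psi_2\chi(x')e_n$, where $\chi$ is a cut-off. This gives
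$$\int J\psi_2\chi\le C\int_{\{|\nu_n|\le1/2\}}|x_n|J(1+|\nabla\nu|)=o(\cE).$$
So $h\to0$ in $L^1_{loc}$. Choosing the direction of $e_n+\sqrt\cE\,V(0)$ gives $\cE(\theta\varrho)\le(C\theta^2+o(1))\cE$, and \eqref{decay} follows.

Iterating \eqref{decay}, we find $\cE(\varrho)\le C\cE(R/2)+Ce^{-\sqrt\varrho}$ for $C\le\varrho\le R/2$. Now (ii) follows from Step 1. By \eqref{rev}, any limit of $u_j(x_j+\cdot)$ has $\mu\equiv0$, and (i) follows from Lemma \ref{zero}.
\end{proof}

\section{A stability inequality on the zero set}\label{s4}

In this section and the next, $n=7$. For a regular point $x$ of $Z$, let $\cD_t(x)$ be the intrinsic ball of radius $t$ in the regular part of $Z$. Let $\ell(x)$ be the supremum of those $t$ for which $\cD_t(x)$ is relatively compact in the regular part and $|A|\le1/t$ on it. The \emph{sheet} of $x$ is the component of $Z\cap B_{\ell/10}(x)$ containing $x$. It is a graph of small slope.

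Let $d_\pm(x)$ be the smaller of $\ell(x)/100$ and the distance from $x$ to the zeros lying on the $\pm\nu$ side of its sheet. Put $d=\min(d_+,d_-)$, and $d=d_\pm=0$ at singular zeros. The functions $\ell$ and $d_\pm$ are $1$-Lipschitz along $Z$. The balls of radius $d_\pm/2$ tangent at $x$ on the respective sides contain no zeros. So $(x,t)\mapsto x+t\nu(x)$, $-d_-/2<t<d_+/2$, are coordinates on a \emph{tube}, in which $t$ is the signed distance to $Z$. By Lemma \ref{ball} and \eqref{aff}, for large $d$,
\begin{equation}\label{tube}
|z-t|+|\nabla z-\nu(x)|+|D^2z|\le C(1+|t|)/d\qquad\text{when } |t|\le2\sqrt d .
\end{equation}

\begin{lemma}\label{MP}
Let $d=d(x)$ be large and $T_\pm\le d$. Let $\Omega$ be the part of the tube over $\cD_{d^{3/4}}(x)$ between the levels $z=-T_-$ and $z=T_+$. Suppose that $|D^2z|+|\nabla z-\nu(x)|\le\epsilon(z)$ in $\Omega$, where $\sup\epsilon$ is small and $\int\epsilon\le C\sqrt d$. If $|\rho(z)\cL h|\le f_0(|z|)$ in $\Omega$, then over $\cD_{10}(x)$,
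$$|h|\le\sup_{\{z=\pm T_\pm\}}|h|+C\int f_0+Cd^{-1/4}\sup_\Omega|h| .$$
\end{lemma}

\begin{proof}
For a function $b(z)$ with $b'=\rho b_1$,
\begin{equation}\label{oneD}
\cL b=\div\Big(b_1(z)\frac{\alpha(Q)}{\alpha(w)}\nu\Big)=b_1'+O(\epsilon)(|b_1|+|b_1'|).
\end{equation}
Let $b_1$ be the odd solution of $b_1'=-2f_0/\rho-\frac\omega2|b_1|$. Then $\rho\cL b\le-f_0$ and $\operatorname{osc}b\le C\int f_0$. To handle the lateral boundary, add $Cd^{-3/2}|X'|^2\sup|h|$ to this barrier, where $X'$ is the projection of $X-x$ on $T_xZ$. It contributes $C(d^{-3/2}+d^{-3/4}\epsilon)\sup|h|$ to $f_0$.
\end{proof}

Apply this to $\cP$ with $T_\pm=\sqrt d$. By \eqref{tube} we have $\cP\le C/d$, and we may take $f_0=Cd^{-2}e^{-ct}$. Four applications, followed by interior estimates for \eqref{Peq}, give
\begin{equation}\label{apriori}
\cP\le Cd^{-2}\ \text{ in the tube},\qquad |H|+|\nabla H|\le Cd^{-2}\ \text{ on }Z.
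\end{equation}
By Schauder estimates, sheets rescaled by $d\to\infty$ converge in $C^2$, along subsequences, to smooth minimal hypersurfaces.

\begin{lemma}\label{nonflat}
There is $L$ with the following property. If $d=d(x)$ is large, then some $y\in Z\cap B_{Ld}(x)$ satisfies $|\nu(x)\cdot(y-x)|\ge d/L$.
\end{lemma}

\begin{proof}
Otherwise we may translate, rotate and rescale by $d\to\infty$ so that $Z$ converges locally into $\{x_n=0\}$. The energy away from this plane tends to zero. In $B_1$ there is one sheet, and the energy converges to $\sigma\mathcal H^6$.

We bound the energy elsewhere as in White \cite{white}. Given $K>1$, let $h=|x'|^{-6}-K^{-6}+K_1x_n^2$. For large $K_1$, the trace of $D^2h$ on every hyperplane is positive where $\frac14\le|x'|\le2K$. So $\mathbf T:D^2(h_+^2)\ge c_Kh_+\be$ there. Test $\div\mathbf T=0$ with $\nabla(h_+^2)$, cut off where $|x'|\le\frac12$ and outside a thin slab. We find that the energy is locally bounded.

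Testing with $x_n\chi(x')e_n$ shows that $\cP$ and $J|\nu'|^2$ tend to zero. Horizontal test fields then show that the limit density is constant, hence equal to $\sigma$. So Proposition \ref{flat} applies, in the original variables, with $R/d\to\infty$.

By its part (i), the infimum of the function $d$ on $Z\cap B_{R/2}$ tends to infinity. By repeated halving choose $x'$ there with $d':=d(x')\le d(x)$ and $d\ge d'/2$ on $Z\cap B_{10^4d'}(x')$. By part (ii) and the $C^2$ compactness, $Z$ consists in this ball of one sheet, which becomes flat after rescaling by $d'$. Then $d(x')>d'$, which is absurd.
\end{proof}

Fix $\Lambda_0=L^3\ge1$, $\Lambda=10\Lambda_0\omega$ and $\gamma=1/(200\Lambda_0)$. Put $\hat d_\pm=\min(d_\pm,(1+\gamma/2)d)$. From now on the tube is restricted to $-\hat d_-/2<t<\hat d_+/2$.

\begin{dfn}
Let $d=d(x)$ be large, and take coordinates with $x=0$ and $\nu(x)=e_n$. The point $x$ is \emph{calm} if $|A|\le d^{-10}$ and $|d(\cdot)-d|\le1$ on $\cD_{d^3}(x)$. It is \emph{quiet} if every zero $y$ with $|y'|\le d^{3/2}$ and $|y_n|\le(1+\gamma)d$ is calm and has $d(y)\ge(1-\gamma)d$.
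\end{dfn}

At a calm point, Lemma \ref{slab}(i) applies on both sides with $b=d-3$. At a quiet point, each sheet meeting the above cylinder is almost flat and disjoint from the sheet of $x$ over a radius $d^3/2$. Its slope is therefore $O(d^{-2})$, and in the cylinder it lies within $O(d^{-1/2})$ of a horizontal plane. So part (i) applies with $b=\hat d_\pm-1$, and part (ii) applies on each side where $\hat d_\pm=d_\pm$.

Define $P_\pm(x)=c_0e^{-\omega d_\pm/2}$ if $x$ is quiet and $\hat d_\pm=d_\pm$, and $P_\pm(x)=0$ otherwise. Errors will be measured by
$$E=\begin{cases}e^{-\omega d/2}&\text{at quiet points},\\ e^{-\omega d/2+\sqrt d}&\text{at the other calm points},\\ e^{-d^{1/3}}&\text{elsewhere},\end{cases}
\qquad M(x)=\sup_{\cD_{d/10}(x)}\Big(E+|A|^2+\sup_t\cP(\cdot+t\nu)\Big),$$
where $t$ ranges over the tube. By \eqref{apriori}, $e^{-\omega d/2}\le M\le Cd^{-2}$.

\begin{lemma}\label{local}
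Let $\Pi$ solve $(\Pi'/\rho)'=-|A(x)|^2$ with $\Pi(\pm\infty)=P_\pm(x)$. As $d(x)\to\infty$,
\begin{equation}\label{toda}
\cP(x+t\nu)=\Pi(t)+o(M)\ \text{ in the tube},\qquad \sigma H=P_+-P_-+o(M),\qquad \nabla H=o(M).
\end{equation}
Moreover, if a bar denotes the mean over $\cD_{d/2}(x)$, then
\begin{equation}\label{self}
M(x)\le C\,\overline{|A|^2}+C\sup_{\cD_{d/10}(x)}E+o(1)\,\overline M .
\end{equation}
\end{lemma}

\begin{proof}
Let $T\to\infty$ slowly. Take $T_\pm=\hat d_\pm/2-T$ at quiet points, $T_\pm=d/2-T$ at the other calm points, and $T_\pm=\sqrt d$ elsewhere. The hypotheses of Lemma \ref{MP} hold with $\sup\epsilon=o(1)$, and $|z-t|\le\epsilon$. This follows from \eqref{tube} in the last case. In the first two it follows from Lemma \ref{slab}(i) and \eqref{aff}, with $\epsilon=C(d^{-1/2}+e^{-\omega(T+T_\pm-|z|)})$.

Integrate $1-\vs\le CM/\rho$ along the gradient lines of $z$. This gives $|z-t|\le CM/\rho$ in $\Omega$. So by \eqref{aff},
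\begin{equation}\label{D2}
|D^jz|\le C_j\big(\sqrt M+\min(M/\rho,\sup\epsilon)\big),\qquad j\ge2 .
\end{equation}
For bounded $t$ the same bound holds over $\cD_{d/20}(x)$. There \eqref{Peq} gives $\|\cP\|_{C^3}+\|H\|_{C^2}\le CM$. By Schauder estimates on the sheet, $|A|^2=|A(x)|^2+o(M)$ on $\cD_{2d^{3/4}}(x)$. By interpolation this also holds on the level sets in $\Omega$ with $t$ bounded.

Apply Lemma \ref{MP} to $h=\cP-\Pi(z)$. By \eqref{Peq}, \eqref{oneD} and \eqref{D2}, we may take $f_0=o(M)$ on bounded intervals, and
$$f_0\le CMe^{-c|z|}+C\rho\min(M/\rho,\sup\epsilon)^2$$
everywhere. Hence $\int f_0=o(M)$. On and beyond the level $z=\pm T_\pm$ we have $\cP=P_\pm+o(E)$. This follows from Lemma \ref{slab}(ii) if $P_\pm>0$, and from $\cP\le W$ and Lemma \ref{ball} if $P_\pm=0$. The first claim follows.

By interpolation it holds in $C^2$ near $x$. Since $\rho$ is even, $\sigma\Pi'(0)/\rho(0)=P_+-P_-$. So $H=\partial_\nu\cP/J$ gives the rest of \eqref{toda}.

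Finally, $\Pi\le C(|A|^2+E)$, and Schauder estimates give $\sup_{\cD_{d/10}}|A|^2\le C\overline{|A|^2}+Cd\,\overline M^{\,2}$. Here we used $\sup_{\cD_{d/5}}M\le C\overline M$, which holds because $M$ is a supremum over discs. This proves \eqref{self}.
\end{proof}

We now fix the conventions for integration. Suppose that $Z$ is not a hyperplane, so that $d$ is finite. Let $s_0$ be large, and in particular so large that $\cB=\{x\in Z:d\le3s_0\}$ is not empty. Put
$$\eta=(1+|X|^2/R^2)^{-2},\qquad N=\int_{\{\dist(X,\cB)<1\}}\eta^2\,dX,\qquad \int_Zf:=\int_{\{d>s_0\}}f\eta^2\,d\mathcal H^6 .$$
Since the tube is embedded, $\int_Z1\le CR^7$. Below, $o(1)$ denotes a quantity that is small when $s_0$ is large. The constant in $O(N)$ may depend on $s_0$, but not on $R$ or on the test functions. The radius $R$ is always chosen last. As $N\ge c$ for large $R$, terms that vanish as $R\to\infty$ are $O(N)$.

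A pair $(\zeta,F)$ is \emph{admissible} if the following hold.
\begin{itemize}
\item $F:[0,\infty)\to(0,1]$ is nonincreasing, $|F'|\le\Lambda F$, and $F(t)=O(e^{-3\omega t/4})$ as $t\to\infty$.
\item $\zeta$ is Lipschitz along $Z$, and $F(d)\le\zeta\le CF(d)$.
\item $F$ is constant on $[0,2s_0]$, and $\zeta=F(0)$ where $d\le2s_0$.
\end{itemize}
In the integrals below, the region $d>\log^2R$ then contributes a vanishing amount. Elsewhere $\eta$ is constant up to a factor tending to $1$ over distances $d^4$. We use this without comment.

Derivatives of $\eta$ are handled as follows. For every $\delta>0$,
\begin{equation}\label{cut}
R^{-2}\int_Zd\,\zeta^2\le\delta\int_Z\zeta^2M+C_{\delta,F}R^{-1}\log^8R .
\end{equation}
Indeed, where $d\le\log^2R$ and $R^{-2}d>\delta e^{-\omega d/2}$, we have $\zeta^2\le C_{\delta,F}R^{-6}\log^6R$.

\begin{prop}\label{stab}
Let $(\zeta,F)$ be admissible and $R$ large. With $\mathcal R=O(N)+\int_Zd^{-10}\zeta^2|\nabla d|^2$, we have
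\begin{align}
\int_Z\zeta^2M&\le C\int_Z|\nabla\zeta|^2+\mathcal R,\label{st1}\\
\sigma\int_Z|A|^2\zeta^2+\omega\sum_\pm\int_ZP_\pm F(d_\pm)^2&\le(\sigma+o(1))\int_Z|\nabla\zeta|^2+\mathcal R.\label{st2}
\end{align}
\end{prop}

\begin{proof}
\emph{Step 1.} We prove \eqref{st2} with the extra term $o(1)\int_Z\zeta^2M$ on the right. Let $\kappa(s)=s\alpha'(s)/\alpha(s)$, which is a smooth function of $s^2$. Expand $\mathcal Q(Q(u)\psi)$, and use \eqref{main} tested with $QQ'\kappa(Q)\psi^2$. Since $W'=Q\alpha'(Q)Q'$, we obtain
$$\mathcal Q(Q\psi)=\int Q^2\cA\nabla\psi\cdot\nabla\psi+Y\cdot\nabla\psi^2+G\psi^2,$$
where
$$Y=QQ'\big(\kappa(w)-\kappa(Q)\big)\alpha(w)\nu,\qquad G=Q'^2J\big(\kappa(w)-\kappa(Q)\big)+Q\big(Q'\kappa(Q)\big)'\big(Q\alpha(Q)-J\big).$$
Thus $|Y|+|G|\le CQ\cP$. Taylor expansion at $w=Q$ gives $G=((\log\rho)''(z)+o(1))\cP$ as $\vs\to1$. By Lemma \ref{local}, the integral of $G$ over a fibre of the tube is, up to $o(M)$,
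\begin{equation}\label{gain}
\int_\R(\log\rho)''\,\Pi=-\omega(P_++P_-)-\sigma|A|^2 .
\end{equation}

Fix $\delta>0$. Choose a Lipschitz $\theta:\R\to[0,1]$, equal to $1$ near $-\infty$ and to $0$ on $[0,\infty)$, with $\int\theta'^2/|\vs_0'|\le1+\delta$. A suitable function of $\vs_0$ will do. For $X\in\R^7$ let $x$ be a nearest zero, let $D=|X-x|$, and let $\hat d=\hat d_\pm(x)$ according to the side. Define
\begin{equation}\label{ext}
\tilde\zeta(X)=F\big(\max(2D,\hat d)\big)+\theta(D-\hat d/2)\big(\zeta(x)-F(\hat d)\big).
\end{equation}
Outside the tube this equals $F(2D)$, so it is well defined and locally Lipschitz. We take $\psi=\tilde\zeta\eta$ and list the contributions.
\begin{itemize}
\item Points $X$ with $x\in\cB$ contribute $O(N)$.
\item The term $\theta\nabla\zeta$ of the gradient contributes at most $(\sigma+o(1))\int_Z|\nabla\zeta|^2$, by \eqref{tube} and Lemma \ref{ball}.
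\item The rest of the gradient is $O(F(d))$ and is supported where $D\ge\hat d/2-C_\delta$. On a side with $P_\pm=0$, Lemma \ref{ball} bounds all remaining terms from that region by $d^Ce^{-\omega\hat d/2}\zeta^2=o(E)\zeta^2$ per unit disc of $Z$. This includes the points outside the tube.
\item On a side with $P_\pm>0$ we have $D\le\hat d/2+o(1)$ and $\nabla\hat d=o(1)$. By Lemma \ref{slab}(ii), the rest of the gradient contributes at most $(1+\delta)\omega P_\pm(\zeta-F(d_\pm))^2+o(M)\zeta^2$.
\item The terms with $Y$ and $\nabla\eta$ are absorbed by Young's inequality, $M=o(1)$ and \eqref{cut}.
\end{itemize}
Since $\zeta\ge F(d_\pm)$, we have $\zeta^2-(\zeta-F(d_\pm))^2\ge F(d_\pm)^2$. With \eqref{gain}, Step 1 follows.

\emph{Step 2.} For $0\le h\le Cd^{-2}$, Poincar\'e's inequality on discs of radius $d$ gives
\begin{equation}\label{poinc}
\int_Z\zeta^2\,\overline h\le C\int_Z\zeta^2h+C\int_Z|\nabla\zeta|^2+O(N).
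\end{equation}
We apply this in \eqref{self}. It remains to estimate $\zeta^2\sup E$.

Suppose $x$ is not calm. Enlarge a disc about $x$ until one of the two defining inequalities becomes an equality. Since $|\nabla A|\le C$ and $|\nabla d|\le1$, we get
$$d^{-C}\zeta(x)^2\le\int_{\cD_{2d^3}(x)\cap\{|d(\cdot)-d|\le2\}}\zeta^2(|A|^2+|\nabla d|^2).$$

Suppose $x$ is calm but not quiet, and let $y$ be a zero violating the definition. Then $d(y)\le(1+2\gamma)d$, so $\zeta(x)^2\le Ce^{\omega d/5}\zeta(y)^2$. Either $y$ is not calm, or $d(y)<(1-\gamma)d$ and $\zeta(x)\le C\zeta(y)$. In both cases $(\zeta^2E)(x)\le e^{-cd}(\zeta^2E)(y)$, unless $y\in\cB$.

These comparisons have multiplicity at most $d^C$, whereas $E$ and $e^{-cd}$ decay faster than every power of $d$. If $x$ is not calm, we apply the first comparison at $x$. If $x$ is calm, then $\zeta$ is comparable to $\zeta(x)$ on $\cD_{d/10}(x)$, and we apply them at the points of this disc that are not quiet. If all its points are quiet, then $\sup E\le C\max P_\pm(x)$. Therefore
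$$\int_Z\zeta^2M\le C\int_Z\zeta^2\big(|A|^2+\max P_\pm\big)+C\int_Z|\nabla\zeta|^2+o(1)\int_Zd^{-10}\zeta^2|\nabla d|^2+O(N).$$
Since $\zeta^2\max P_\pm\le C\sum P_\pm F(d_\pm)^2$, Step 1 now gives \eqref{st1} and then \eqref{st2}.
\end{proof}

\section{Estimates for the gap and the reach}\label{s5}

Theorem B enters only through the next lemma.

\begin{lemma}\label{root}
Given $\epsilon_1>0$, there are $c,C>0$ with the following property. Let $0<\vartheta<\frac1{10}$. If $s=d(x)\ge\epsilon_1\ell(x)/2$, and $s$ is large in terms of $\vartheta$, then
$$\int_{Z\cap B_{Cs}(x)\cap\{\vartheta s\le d\le2\vartheta s\}}|\nabla d|^2\,d\mathcal H^6\ge c(\vartheta s)^6 .$$
\end{lemma}

\begin{proof}
Limits of rescaled sheets are two-sided and minimal. They are stable, by \eqref{SZ} with a test function that is constant along fibres and cut off at $|t|=\sqrt d$. Theorem B and the usual point selection give a curvature estimate for such hypersurfaces. Hence there is an absolute constant $C_0$ such that $|A(x')|\le C_0/\tau$ whenever $d\ge\vartheta'\tau$ on $\cD_\tau(x')$ and $\tau$ is large in terms of $\vartheta'>0$.

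As $\ell(x)\le2s/\epsilon_1$, it follows that the intrinsic distance from $x$ to $\{d\le\vartheta s/2\}$ is at most $Cs$. Take a shortest path to this set. At the point of the path at distance $\tau\ge\vartheta s/4$ from its end, the disc of radius $c\tau$ is a graph of small slope. Form a chain of such discs with geometrically decreasing $\tau_j$. The function $h=\min(1,\log_2^+(d/\vartheta s))$ equals $1$ on the first disc and $0$ on the last. By Poincar\'e's inequality,
$$1\le C\sum_j\tau_j^{-2}\|\nabla h\|_{L^2}\le C(\vartheta s)^{-2}\|\nabla h\|_{L^2}.\qedhere$$
\end{proof}

For large $S$, define $\phi$ by $\phi(0)=0$ and $\phi'(t)=\min(\frac32\omega,(t-S)_+/S^2)$. Uniformly in $S$,
\begin{equation}\label{phi}
(1+t\phi'(t))^2\le Ce^{\phi(t)-\phi(t/2)} .
\end{equation}
For $0<\epsilon<1$ put $m(t)=\max(t,2s_0)^{-5-\epsilon}e^{-\phi(t)}$.

\begin{prop}\label{gap}
If $s_0$ is large in terms of $\epsilon$, then uniformly in $S$, for large $R$,
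$$\int_Zm(d)\Big(\frac{|\nabla d|^2}d+M\Big)=O(N).$$
\end{prop}

\begin{proof}
In this proof constants may depend on $\epsilon$. Let
$$\Gamma=\int_Zm(d)\Big(\phi'(d)+\frac\epsilon{2d}\Big)|\nabla d|^2,\qquad I=\sum_\pm\int_ZP_\pm\,m(d_\pm).$$
With $F=\sqrt m$, the pair $(F(d),F)$ is admissible, and $\int_Z|\nabla F(d)|^2\le(\frac38\omega+o(1))\Gamma$. By Proposition \ref{stab},
\begin{equation}\label{g1}
I\le\big(\tfrac38\sigma+o(1)\big)\Gamma+O(N),\qquad \int_ZmM\le C\Gamma+O(N).
\end{equation}

Let $\epsilon_1\ll\sqrt\epsilon$. Where $d\le\epsilon_1\ell$, the function $d$ is the distance to the zeros off the sheet, so it is semiconcave. Let $x$ be a point of twice differentiability, let $y$ be a nearest such zero, and put $\bn=(x-y)/d$. Then $\nabla d$ is the tangential part of $\bn$. Comparison with $|\cdot-y|$ gives
$$\Delta d\le(6-|\nabla d|^2)/d-(\bn\cdot\nu)H .$$
We use this if $|\nabla d|^2\ge6/(6+\epsilon/2)$. Otherwise $\bn$ makes an angle at least $c$ with the sheet of $x$. Then a ball of radius $cd$ without zeros touches $Z$ at $y$, and Lemma \ref{contact} applies. Move $x$ and $y$ simultaneously, matching the tangent spaces by the smallest rotation. This gives
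$$\Delta d\le|\nabla d|^2/d-(\bn\cdot\nu)H+H^{\bn}(y).$$
In both cases the first term on the right is at most $(5+\epsilon/2)|\nabla d|^2/d$.

By \eqref{toda}, the integral of $-m(\bn\cdot\nu)H$ is at most $I/\sigma+o(1)\int_ZmM$. In the second case, $x$ is the first zero on the normal ray from $y$. So $y\mapsto x$ is injective for each side. Its Jacobian is bounded, because $d|A(y)|\le C$ and the ray is transversal. Also $d(y)\le d(x)$. If $P_\pm(y)>0$ on the relevant side, the Jacobian is $1+o(1)$ and $d(x)=d_\pm(y)+o(1)$. By \eqref{toda} at $y$, the integral of $m(d(x))H^{\bn}(y)$ is at most
$$(1+o(1))I/\sigma+o(1)\int_ZmM+O(N).$$

Multiply the inequality for $\Delta d$ by $m\eta^2$, cut off where $d\ge\epsilon_1\ell/2$ and where $d\le2s_0$, and integrate by parts. We have $-m'=m(\phi'+(5+\epsilon)/d)$. Using \eqref{cut} and \eqref{g1}, we obtain
\begin{equation}\label{g2}
\Gamma\le\big(\tfrac34+o(1)\big)\Gamma+C\int_{Z\cap\{d\ge\epsilon_1\ell/2\}}m\Big(\phi'+\frac1d\Big)+O(N).
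\end{equation}

Cover the part of the last domain where $s\le d\le2s$ by discs of radius $cs$ with bounded overlap. Their tubes have volume $cs^7$, so the concentric balls of radius $Cs$ also have bounded overlap. By \eqref{phi}, each disc contributes at most $Cs^{-\epsilon}e^{-\phi(s/2)}\eta^2$. By Lemma \ref{root}, the corresponding ball contributes at least $c(\vartheta s)^{-\epsilon}e^{-\phi(s/2)}\eta^2$ to the part of $\Gamma$ where $d\asymp\vartheta s$. The exception is $\vartheta s\le3s_0$; these discs lie within a bounded distance of $\cB$, by the proof of that lemma, and contribute $O(N)$.

Summing over dyadic $s$, the last integral in \eqref{g2} is at most $C\vartheta^\epsilon\Gamma+O(N)$. Choose $\vartheta$ small and then $s_0$ large. We get $\Gamma=O(N)$, and \eqref{g1} completes the proof.
\end{proof}

We turn to the reach. Let $\delta>0$ be small and $\beta=\sqrt{1-\delta^2}$. Where $d$ is large in terms of $\delta$, define
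$$r(x)=\inf\{t>0:\ \dist(x+t\nu,Z)\le\beta t\ \text{ or }\ \dist(x-t\nu,Z)\le\beta t\},\qquad f=\log r .$$
By Lemma \ref{nonflat}, $d/2\le r\le\Lambda_0d$. Let $\mathsf k(x,y)=2\nu(x)\cdot(y-x)/|x-y|^2$. Then
\begin{equation}\label{two}
r\,|\mathsf k(x,y)|\le1+\frac{\delta^2r^2}{|x-y|^2}\qquad\text{for all }y\in Z\setminus\{x\},
\end{equation}
with equality at some \emph{contact point} $y$. Put
$$\mathcal G=\big(|\nabla f|^2-r^2|A\nabla f|^2\big)_+ .$$

\begin{lemma}\label{reach}
The function $r$ is locally semiconcave, $|\nabla r|\le C_\delta$, and almost everywhere
\begin{equation}\label{req}
\Delta f\le(1+C\delta)|A|^2-\tfrac14\mathcal G+C\delta|\nabla f|^2+C_\delta\frac{(H^{\bn}(y))_+}d+o(M).
\end{equation}
Here $y$ is a contact point, $\bn$ is the inner normal at $y$ of the touching ball, and $C$ is independent of $\delta$.
\end{lemma}

\begin{proof}
Scale so that $r(x)=1$, and orient $\nu$ towards the touching ball. The sheet of $x$ is $o(1)$-close in $C^2$ to a hypersurface with bounded derivatives of all orders. Let $a_i$ be its principal curvatures at $x$, with directions $e_i$, so that $\partial_i\nu=-a_ie_i$. Averaging \eqref{two} over the two points above $\pm\sqrt\delta\,e_i$ gives $|a_i|\le1+C\delta$.

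Next, $|x-y|^2\ge c\delta$. Indeed, suppose $y$ lies on the sheet above a short tangent vector $\xi$. Then
$$\mathsf k(\xi)=\tfrac34\mathsf k(2\xi)+\tfrac14\mathsf k(-2\xi)+O(|\xi|^2)+o(1),$$
and \eqref{two} gives $\delta^2|\xi|^{-2}\le C|\xi|^2+o(1)$. It follows that $r$ is a simple root of \eqref{two} with equality, uniformly in $y$. So $r$ is locally a minimum of uniformly smooth functions. This gives the first two claims.

Let $b=\beta-\bn\cdot\nu$ and $b_1=1-\bn\cdot\nu$. From $y-x=\nu-\beta\bn$ we get $|x-y|^2=\delta^2+2\beta b$. Hence
$$b\ge c\delta,\qquad \epsilon_2:=\frac{1-\beta}{b_1}=O(\delta),\qquad \sum_in_i^2=\delta^2+2\beta b-b^2,$$
where $n_i=\bn\cdot e_i$. The function $|x+r\nu-y|^2-\beta^2r^2$ on $Z\times Z$ has a minimum at $(x,y)$, and $Z$ is smooth at $y$ by Lemma \ref{contact}. Let $v_i=\partial_i(x+r\nu)=(1-a_i)e_i+r_i\nu$. The first order condition is
\begin{equation}\label{first}
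\bn\cdot v_i=\beta r_i,\qquad\text{that is,}\qquad (1-a_i)n_i=b\,r_i .
\end{equation}

The reflected vectors $\tau_i=e_i+n_i(\nu-\bn)/b_1$ form an orthonormal basis of $T_yZ$, and $\tau_i\cdot\nu=n_i$. If $\top$ denotes projection on $T_yZ$, then $v_i^\top=(1-a_i)\tau_i+\epsilon_2r_i\nu^\top$. Move $x$ in the direction $e_i$ and $y$ in the direction $\pm\tau_i$, with the minus sign exactly when $a_i>1$. Sum the second derivatives, and use $\Delta x=-H\nu$ and $\Delta\nu=\nabla H-|A|^2\nu$. We get
\begin{gather*}
\beta b\,\Delta r\le\sum_iI_i+\beta\big(H^{\bn}(y)-(\bn\cdot\nu)H+\bn\cdot\nabla H\big),\\
I_i=|v_i^\top\mp\tau_i|^2-\beta(\bn\cdot\nu)a_i^2-2\beta a_ir_in_i .
\end{gather*}
If $a_i\le1$, then $I_i=(\beta b+\delta^2)a_i^2-2(\beta+\epsilon_2)a_ir_in_i+O(\delta^2b)r_i^2$. By \eqref{first}, and since $\frac{1+a}{1-a}\ge\frac{1-a^2}4$ on $[-1,1)$,
$$\frac{I_i}{\beta b}-r_i^2\le(1+C\delta)a_i^2-\tfrac14(1-a_i^2)r_i^2+C\delta r_i^2 .$$
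If $a_i>1$, then $r_i^2\le C\delta$ and
$$I_i\le(2-a_i)^2+(\beta b-1)a_i^2+4(a_i-1)+C\delta^2=\beta b\,a_i^2+C\delta^2 .$$
So the same inequality holds. Summing over $i$, undoing the scaling and using \eqref{toda} proves \eqref{req}.
\end{proof}

Without the term $\mathcal G$, inequality \eqref{req} leads exactly to the growth exponent $4$, which is not enough. The next lemma supplies the margin.

\begin{lemma}\label{strict}
For every $\epsilon_3>0$ there is $K$ with the following property. If $\delta$ is small and $d=d(x)$ is large in terms of $\delta$, then
$$\int_{\cD_{d/10}(x)}|\nabla f|^2\le\int_{\cD_{d/5}(x)}K\mathcal G+\epsilon_3|A|^2 .$$
\end{lemma}

\begin{proof}
Suppose this fails along a sequence with $K\to\infty$, $\delta\to0$ and $d\to\infty$. Rescale so that $d(x)=1$. The operator norm of $rA$ exceeds $\frac12$ somewhere in $\cD_{1/10}$, since otherwise $\mathcal G\ge\frac34|\nabla f|^2$. By the $C^2$ compactness, $\int_{\cD_{1/5}}|A|^2\ge c$. So $\int_{\cD_{1/10}}|\nabla f|^2\ge c\epsilon_3$.

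Along a subsequence the zero sets converge to a closed set $Z_\infty$. By \eqref{two}, $1/r$ converges uniformly to the Lipschitz function $1/r_\infty=\sup_{y\in Z_\infty}|\mathsf k(\cdot,y)|$. Lemmas \ref{reach} and \ref{contact} give $\Delta(1/r)\ge-C$. So the convergence is strong in $H^1_{loc}$, and $\mathcal G=0$ almost everywhere in the limit disc.

In the limit $r_\infty|A(e,e)|\le1$ for unit vectors $e$. Hence $\nabla r_\infty$ lies almost everywhere in the span of the principal directions $e$ with $r_\infty|A(e,e)|=1$. Along the geodesic in such a direction,
$$\mathsf k=A(e,e)+\tfrac t3\nabla_eA(e,e)+O(t^2).$$
Since $|\mathsf k|\le1/r_\infty$, this forces $\nabla_eA(e,e)=0$. Along the same geodesic $1/r_\infty\ge|A(e,e)|$, with equality at $t=0$. So $\partial_er_\infty=0$. Thus $\nabla r_\infty=0$ almost everywhere, a contradiction.
\end{proof}

For $q=2+\epsilon$ and large $s$, put
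$$\xi(t)=e^{-\phi(2\Lambda_0t)},\qquad \zeta_s=\min\big(1,(s/r)^q\big)\xi(d),\qquad F_s(t)=\min\big(1,(s/\Lambda_0t)^q\big)\xi(t),$$
with $\zeta_s=1$ on $\cB$. The pair $(\zeta_s,F_s)$ is admissible.

\begin{prop}\label{bounded}
There are $\epsilon$, $\delta$ and $s_0$ such that, uniformly in $s$,
$$\int_Z\zeta_s^2\big(M+|\nabla f|^2\big)=O(N),$$
provided that $S$ is large in terms of $s$, and $R$ is large in terms of $S$.
\end{prop}

\begin{proof}
By \eqref{phi} and Proposition \ref{gap},
\begin{equation}\label{far}
\int_Z\Big(\frac sd\Big)^{2q}|\nabla\xi(d)|^2+\int_{Z\cap\{2\Lambda_0d\ge S\}}\Big(\frac sd\Big)^{2q}\frac{e^{-\phi(d)}}dM\le s^{2q}S^{-\epsilon}O(N).
\end{equation}
We take $S^\epsilon\ge s^{2q+1}$. By the same proposition, $\mathcal R=O(N)$ in Proposition \ref{stab}. Write
$$X=\int_Z\zeta_s^2|\nabla f|^2,\qquad X_1=\int_{Z\cap\{r>s\}}\zeta_s^2|\nabla f|^2,\qquad Y=\int_Z\zeta_s^2|A|^2 .$$
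For $s_0$ large in terms of $\delta$, Proposition \ref{stab} gives
\begin{equation}\label{b1}
Y\le(1+\delta)q^2X_1+O(N),\qquad \int_Z\zeta_s^2M\le CX_1+O(N).
\end{equation}
Sum Lemma \ref{strict} over a covering by discs. As in \eqref{poinc}, replacing $\xi(d)$ by its mean on each disc costs a constant factor and an error controlled by \eqref{far}. We obtain $\theta>0$, independent of $\delta$ and $\epsilon$, with
\begin{equation}\label{b2}
\theta X\le\frac14\int_Z\zeta_s^2\mathcal G+\frac\theta{10}Y+O(N).
\end{equation}

We next treat the term with $H^{\bn}(y)$ in \eqref{req}. By Lemma \ref{contact} it is $o(d^{-2})$. Where $r|A|+|\nabla r|\ge\frac1{10}$, it is therefore at most $\delta(|A|^2+|\nabla f|^2)$. Elsewhere \eqref{first} gives $b\ge1$. The relation $x+r\nu(x)-\beta r\bn(y)=y$ then determines $(x,r)$ locally as a function of $y$. This function has bounded derivative, since $r|A(y)|\le C$. Its multiplicity is bounded in each dyadic range of $d(x)$, by the $C^2$ compactness and the disjointness of the tubes. Also $d(y)\le|x-y|\le2\Lambda_0d(x)$, and $|H(y)|\le CM(y)$ unless $y\in\cB$. By the area formula, \eqref{far} and \eqref{b1}, this part contributes at most
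$$C_\delta\int_Z\min\big(1,(s/d)^{2q}\big)\frac{e^{-\phi(d)}}dM+O(N)\le o(1)X_1+O(N).$$

Now multiply \eqref{req} by $\zeta_s^2\eta^2$, cut off where $d\le2s_0$, and integrate by parts. With \eqref{cut} we get
$$2qX_1+\frac14\int_Z\zeta_s^2\mathcal G\le(1+C\delta)Y+C\delta X+O(N).$$
Inserting \eqref{b1} and \eqref{b2} gives
$$\theta X\le\Big[\Big(1+\frac\theta{10}\Big)q^2-2q\Big]X_1+C\delta X+O(N).$$
The bracket equals $\frac25\theta$ at $q=2$. Choose $\epsilon$ so that it is at most $\theta/2$, then $\delta$ small, and then $s_0$ large. We get $X=O(N)$, and \eqref{b1} completes the proof.
\end{proof}

\section{De Giorgi type results}\label{s6}

\begin{thm}\label{thm7}
Assume \emph{($\Phi$)} and \emph{(W)}, and let $n\le7$. Every stable solution of \eqref{main} is either one of the constants $\pm1$ or of the form $u(x)=g(a\cdot x+b)$ with $|a|=1$.
\end{thm}

\begin{proof}
Adding variables, we may assume $n=7$. The only stable constants are $\pm1$. Let $u$ be nonconstant. Then $Z\ne\emptyset$ by Lemma \ref{ball}. If $Z$ is a hyperplane, Lemma \ref{ball} with $R\to\infty$ gives $|z|=\dist(\cdot,Z)$, and $u$ is planar.

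Suppose that $Z$ is not a hyperplane, and fix $\epsilon,\delta,s_0$ as in Proposition \ref{bounded}. By Lemma \ref{zero} there are $L_1,c_1>0$, depending on $s_0$, such that
\begin{equation}\label{badmass}
\int_{B_{L_1}(x)}\mu\ge c_1\qquad\text{for all }x\in\cB .
\end{equation}

Let $s$ be large. The sum of $\zeta_\tau^21_{\{4\Lambda_0d\ge\tau\}}$ over dyadic $\tau\in[\sqrt s,s]$ is at most $C\zeta_s^2$. By Proposition \ref{bounded} and \eqref{far}, some such $\tau$ satisfies
$$\int_Z|\nabla\zeta_\tau|^2+\int_{Z\cap\{4\Lambda_0d\ge\tau\}}\zeta_\tau^2M\le\frac{O(N)}{\log s}.$$
Let $\tilde\zeta$ be the extension \eqref{ext} of $(\zeta_\tau,F_\tau)$. For large $s$ it equals $1$ within distance $L_1$ of $\cB$.

We estimate $\int W|\nabla\tilde\zeta|^2\eta^2$ as in Step 1 of Proposition \ref{stab}. Points whose nearest zero has $4\Lambda_0d\ge\tau$ contribute $O(N)/\log s$. At the other points, $\nabla\tilde\zeta$ vanishes unless $2D\ge\tau/\Lambda_0$. By Lemma \ref{ball} and $M\ge e^{-\omega d/2}$, they contribute at most $e^{-c\tau}(\int_Z\zeta_s^2M+O(N))$. The term with $\nabla\eta$ is at most $N/\log s$ for large $R$, by \eqref{cut}.

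Since $w^2|\cA|\le CW$, inequalities \eqref{SZ} and \eqref{badmass} give
$$c_2N\le\int\mu\,\tilde\zeta^2\eta^2\le\frac{O(N)}{\log s},$$
where $c_2>0$ is independent of $s$. As $0<N<\infty$, this is impossible for large $s$.
\end{proof}

The passage to monotone solutions follows Alberti, Ambrosio and Cabr\'e \cite{aac} and Jerison and Monneau \cite{jm}, as in \cite{oai}. Proposition \ref{flat} supplies the last step.

\begin{thm}\label{thm8}
Assume \emph{($\Phi$)} and \emph{(W)}, and let $n\le8$. Every solution of \eqref{main} with $\partial_nu>0$ is of the form $u(x)=g(a\cdot x+b)$ with $|a|=1$.
\end{thm}

\begin{proof}
We may assume $n=8$. Since $\nabla u\ne0$, the solution is smooth. The function $\partial_nu$ is a positive solution of the linearized equation, so $u$ is stable. The limits $u^\pm$ as $x_n\to\pm\infty$ are stable solutions in $\R^7$. By Theorem \ref{thm7} they are planar or equal to $\pm1$. By \eqref{cal} they minimize $\int\be$ under compactly supported perturbations.

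By \cite[Theorem 4.4]{aac}, a monotone solution minimizes the energy in each ball among the functions that have its boundary values and lie between its two limits. Truncating an arbitrary competitor by the minimizers $u^-$ and $u^+$ does not increase its energy. So $u$ is a minimizer. Comparison with a constant gives $\int_{B_R}\be\le CR^7$.

The Modica--Mortola theorem holds for this energy \cite{bou}, with surface tension $\sigma$. The lower bound is \eqref{cal}, and the upper bound is given by $g$ of the signed distance. By the usual consequence for minimizers, a sequence of blow-downs of $u$ converges to $2\cdot1_U-1$, where $U$ locally minimizes perimeter, and the energies converge to $\sigma|D1_U|$.

By Lemma \ref{ident}, $U$ is a nontrivial cone, and $\partial_n1_U\ge0$. In $\R^8$ such a cone is a half-space. This is De Giorgi's argument for the Bernstein theorem; see \cite[Chapter 17]{giu}. If $a$ is the inner normal of $U$, then $\int_{B_R}\be-\partial_a\Theta(u)=o(R^7)$ along the sequence. Proposition \ref{flat}(i), applied with $u_j=u$ and a fixed zero $x_j$, shows that $z$ is affine.
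\end{proof}

Our argument treats a single equation, and it uses $p\ge2$ and condition (W). The following questions are not answered here.

\begin{open}
Do Theorems \ref{thm7} and \ref{thm8} hold for the singular $p$-Laplacian, $1<p<2$, and for general nonlinearities?
\end{open}

\begin{open}
Do they extend to the quasilinear symmetric systems of \cite{faz}, for which no analogue of Theorem A is known?
\end{open}

\begin{thebibliography}{99}
\bibitem{aac} G. Alberti, L. Ambrosio, X. Cabr\'e, On a long-standing conjecture of E. De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property, Acta Appl. Math. 65 (2001).
\bibitem{ac} L. Ambrosio, X. Cabr\'e, Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi, J. Amer. Math. Soc. 13 (2000).
\bibitem{and} B. Andrews, Noncollapsing in mean-convex mean curvature flow, Geom. Topol. 16 (2012).
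\bibitem{bou} G. Bouchitt\'e, Singular perturbations of variational problems arising from a two-phase transition model, Appl. Math. Optim. 21 (1990).
\bibitem{bre} S. Brendle, A sharp bound for the inscribed radius under mean curvature flow, Invent. Math. 202 (2015).
\bibitem{cgs} L. Caffarelli, N. Garofalo, F. Segala, A gradient bound for entire solutions of quasi-linear equations and its consequences, Comm. Pure Appl. Math. 47 (1994).
\bibitem{cfffs} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra, Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional, arXiv:2609.30194.
\bibitem{dg} D. Danielli, N. Garofalo, Properties of entire solutions of non-uniformly elliptic equations arising in geometry and in phase transitions, Calc. Var. Partial Differential Equations 15 (2002).
\bibitem{dkw} M. del Pino, M. Kowalczyk, J. Wei, On De Giorgi's conjecture in dimension $N\ge9$, Ann. of Math. 174 (2011).
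\bibitem{far} A. Farina, Stable solutions of $-\Delta u=e^u$ on $\R^N$, C. R. Math. Acad. Sci. Paris 345 (2007).
\bibitem{fsv} A. Farina, B. Sciunzi, E. Valdinoci, Bernstein and De Giorgi type problems: new results via a geometric approach, Ann. Sc. Norm. Super. Pisa Cl. Sci. 7 (2008).
\bibitem{faz} M. Fazly, Entire solutions of quasilinear symmetric systems, arXiv preprint (2015).
\bibitem{gg} N. Ghoussoub, C. Gui, On a conjecture of De Giorgi and some related problems, Math. Ann. 311 (1998).
\bibitem{giu} E. Giusti, Minimal Surfaces and Functions of Bounded Variation, Birkh\"auser, 1984.
\bibitem{hlw} H. Hong, H. Li, G. Wang, preprint on the stable Bernstein theorem in $\R^7$ (2026). The statement is as quoted in \cite{oai}.
\bibitem{jm} D. Jerison, R. Monneau, Towards a counter-example to a conjecture of De Giorgi in high dimensions, Ann. Mat. Pura Appl. 183 (2004).
\bibitem{l1} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$, arXiv:2609.21680.
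\bibitem{l2} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, Sheeting property and rigidity for stable solutions to the Allen--Cahn equation, arXiv:2610.08499.
\bibitem{oai} OpenAI, A positive resolution of De Giorgi's conjecture in dimension eight, preprint (2026), github.com/openai/math.
\bibitem{pw} F. Pacard, J. Wei, Stable solutions of the Allen--Cahn equation in dimension 8 and minimal cones, J. Funct. Anal. 264 (2013).
\bibitem{sav} O. Savin, Regularity of flat level sets in phase transitions, Ann. of Math. 169 (2009).
\bibitem{ssy} R. Schoen, L. Simon, S.-T. Yau, Curvature estimates for minimal hypersurfaces, Acta Math. 134 (1975).
\bibitem{sz} P. Sternberg, K. Zumbrun, A Poincar\'e inequality with applications to volume-constrained area-minimizing surfaces, J. Reine Angew. Math. 503 (1998).
\bibitem{tol} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, J. Differential Equations 51 (1984).
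\bibitem{vss} E. Valdinoci, B. Sciunzi, O. Savin, Flat level set regularity of $p$-Laplace phase transitions, Mem. Amer. Math. Soc. 182 (2006).
\bibitem{wang} K. Wang, A new proof of Savin's theorem on Allen--Cahn equations, J. Eur. Math. Soc. 19 (2017).
\bibitem{ww} K. Wang, J. Wei, Second order estimate on transition layers, Adv. Math. 358 (2019).
\bibitem{white} B. White, Controlling area blow-up in minimal or bounded mean curvature varieties, J. Differential Geom. 102 (2016).
\end{thebibliography}

\end{document}
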